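\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

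\title[Admissible representations of restricted unitary groups]{Admissible representations of restricted unitary groups: classification and multiplicity freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all irreducible admissible unitary representations of the pairs
$(\U(2\infty),\U(\infty)\times\U(\infty))$ and $(\U(\infty)\times\U(\infty),\U(\infty))$,
and show that all admissible factor representations are of type~I. This settles Olshanski's classification problem for these two pairs, the first of which governs the representation theory of the restricted unitary group. The main step extends every admissible factor representation to a lowest weight representation of a matrix Lie algebra over the algebra generated by two projections. As an application, the tensor product of any two irreducible spherical representations is shown to be multiplicity free.
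\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A unitary representation of an infinite dimensional classical group $G$ is called \emph{admissible} for a symmetric subgroup $K$ if, up to a character, its restriction to $K$ is a direct sum of tensor representations. This notion is due to Olshanski. It singles out a tractable part of a unitary dual which as a whole is wild. We consider the pairs
\[ (\U(2\infty),\U(\infty)\times\U(\infty))\qquad\text{and}\qquad(\U(\infty)\times\U(\infty),\U(\infty)).\]
The first one belongs to the restricted unitary group and the restricted Gra\ss{}mannian. The spherical functions of the second one are the characters of $\U(\infty)$.

Kobayashi's propagation theorem \cite{Ko05,Ko13} derives multiplicity freeness of a representation in holomorphic sections from information on a single fiber. Miglioli and Neeb \cite{MN} carried it over to Hilbert bundles on Banach manifolds, among them the restricted Gra\ss{}mannian, with a view to branching problems. These results concern representations that already have a holomorphic realization, such as the semibounded ones classified in \cite{Ne12}. This leaves two questions. What are all the irreducible representations of these groups? Does multiplicity freeness persist beyond the holomorphic ones?

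Olshanski \cite{Ol88,Ol90} constructed large families of irreducible admissible representations by restricting highest weight representations of bigger groups, and conjectured that this method produces all of them; see also the introduction of \cite{Ne14}. For pairs of finite rank he had obtained a classification in \cite{Ol78} and subsequent work. In infinite rank the spherical representations are known \cite{Vo76,VK82,Bo83,Pi90,OO98,OO06}. Nessonov \cite{Nes} treated admissible representations of some complex groups, which are of non-compact type, and Okounkov \cite{Ok97} solved the analogous problem for the infinite symmetric group. We know of no classification for a classical pair of compact type and infinite rank.

The main result of this paper is such a classification for the two pairs above (Theorem~\ref{thm:class}). An irreducible admissible representation is determined by a character of $G$, a spherical function, and finitely many Young diagrams. The spherical function is essentially a product of bosonic and fermionic factors with multiplicities $k(c)$, times a Gaussian. The diagrams specify one irreducible representation of each compact group $\U(k(c))$, almost all of them trivial, and one tensor representation of $G$. Every such datum occurs, and it is realized in a tensor product of Fock spaces, tensor representations and a spherical representation, as Olshanski predicted. All admissible factor representations are of type~I. As a consequence, the tensor product of any two irreducible spherical representations is a multiplicity free direct sum (Theorem~\ref{thm:mf}). No antiholomorphic symmetry enters.

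The key point is that an abstract admissible representation is automatically of lowest weight type for a larger Lie algebra. We show that the operators of $G$, together with those counting the tensor factors for $K$, generate a central extension of $\gl_\infty(\cD)$, where $\cD$ is the algebra generated by two projections (Theorem~\ref{thm:ext}). The lowest weight space then takes over the role that the fiber plays in holomorphic induction \cite{Ne13}. The idea of passing to such an overalgebra is Olshanski's. The way its coordinate algebra is recovered from commutators is that of the theory of root graded Lie algebras \cite{BM92}, and the positivity arguments are modelled on \cite{Ok97}. From the known classification of spherical functions we use only their smoothness. The eight pairs of compact type involving orthogonal or symplectic groups are not treated.

We proceed as follows. Section~\ref{sec:prel} provides a dense space of smooth vectors, and Section~\ref{sec:ext} contains the Extension Theorem. In Section~\ref{sec:pos} we derive the restrictions imposed by unitarity. In Section~\ref{sec:class} we construct the representations and prove the Classification Theorem. Section~\ref{sec:mf} is devoted to tensor products and examples.

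\section{Preliminaries}\label{sec:prel}

\subsection{Admissible representations}

For a countable set $I$, let $\U(I)$ be the group of unitary $I\times I$ matrices differing from the identity in finitely many entries. We treat two cases simultaneously:
\begin{itemize}
\item[(R)] $I=I_1\sqcup I_2$ with both parts infinite, $G=\U(I)$ and $K=\U(I_1)\times\U(I_2)$;
\item[(B)] $I=I_1$ is infinite, $G=\U(I)\times\U(I)$ and $K$ is the diagonal.
\end{itemize}
If $i\in I_\alpha$, we call $\alpha$ the \emph{species} of $i$. Permutations of $I$ are finitary, preserve species, and are viewed as elements of $K$. For $J\subseteq I$, the subgroups acting on the coordinates in $J$ are $G(J)$ and $K(J)$. The letter $S$ always denotes a finite subset of $I$, and representations are unitary and continuous on each $G(S)$. The complexified Lie algebras are $\g$ and $\fk$. A complement of $\fk$ in $\g$ is spanned by the following elements $X_{ij}$: in case (R) the matrix units $e_{ij}$ with $i,j$ of different species, and in case (B) all pairs $(e_{ij},0)$.

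\begin{defn}
Let $(\pi,\cH)$ be a representation of $G$, let $\chi$ be a character of $K$ and put $\kappa:=\chi^{-1}\pi|_K$. The vectors fixed by $\kappa(K(I\setminus S))$ are said to be \emph{supported in $S$}. They form a subspace $\cH^S$ with projection $P_S$. We call $\pi$ \emph{admissible} if $\bigcup_S\cH^S$ is dense for some $\chi$.
\end{defn}

By the Kirillov--Olshanski Theorem (\cite{Ki73,Ol78}; see \cite{Ne14} for a proof), an admissible representation decomposes under $\kappa$ as
\begin{equation}\label{eq:ko}
\cH=\bigoplus_{m=(m_\alpha^\pm)}\cH_m,\qquad
\cH_m=\Big(M_m\otimes\bigotimes_\alpha \ell^2(I_\alpha)^{\otimes m^+_\alpha}\otimes\overline{\ell^2(I_\alpha)}{}^{\otimes m^-_\alpha}\Big)^{\fS_m}.
\end{equation}
Here $M_m$ is a unitary representation of the product $\fS_m$ of the symmetric groups on $m_\alpha^\pm$ letters. Irreducible $M_m$ give irreducible, pairwise inequivalent representations of $K$.

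We call a tensor factor $e_i$ a \emph{positive particle at $i$} and a factor $\bar e_i$ a \emph{negative particle at $i$}. Then $\cH^S$ consists of the vectors whose particles all lie in $S$. Let $\cV$ be the linear span of the spaces $\cH_m\cap\cH^S$. An operator on $\cV$ with a formal adjoint on $\cV$ is bounded on each of these spaces, by the Closed Graph Theorem.

For $i,j$ of the same species, let $T^+_{ij}$ act as $e_{ij}$ on the positive factors and $T^-_{ij}$ as $-e_{ji}$ on the negative ones, in both cases as a derivation. Thus $T_{ij}:=T^+_{ij}+T^-_{ij}=d\kappa(e_{ij})$, and $n_i^\pm:=\pm T^\pm_{ii}$ counts the particles of sign $\pm$ at $i$. Let $J\subseteq I_\alpha$ be infinite with $i,j\in J$. Applying \eqref{eq:ko} to $K(J)$, we see that
\begin{equation}\label{eq:bicomm}
T^\pm_{ij}\in\kappa(K(J))''\quad\text{on every finite sum of spaces }\cH_m .
\end{equation}

Let $R=R^+\sqcup R^-\subseteq I$ be finite. We write $W_R$ for the space of vectors with exactly one particle of sign $\pm$ at each $r\in R^\pm$ and no others. The group $\fS_R$ of permutations of $R$ preserving species and signs acts on it, and $W_R\cong M_m$ for the corresponding $m$.

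\subsection{Spherical functions}

A \emph{spherical function} is a positive definite function $\varphi$ on $G$, continuous on each $G(S)$, such that $\varphi(1)=1$, $\varphi(kgk')=\chi(kk')\varphi(g)$ for $k,k'\in K$ and some character $\chi$, and $\varphi(gh)=\varphi(g)\varphi(h)$ whenever $g,h$ have disjoint supports. The last condition is equivalent to irreducibility of the GNS representation $(\pi_\varphi,\cH_\varphi,\Omega)$ \cite{Ol90}. We say that an admissible representation $\pi$ has the \emph{asymptotic function} $\varphi$ if
\begin{equation}\label{eq:far}
\la\pi(g)\xi,\eta\ra=\varphi(g)\la\xi,\eta\ra\quad\text{for all }S,\ \xi,\eta\in\cH^S,\ g\in G(I\setminus S).
\end{equation}

\begin{lem}\label{lem:asym}
Every admissible factor representation has an asymptotic function, and this function is spherical. For spherical $\varphi$, the representation $\pi_\varphi$ is admissible with asymptotic function $\varphi$. Asymptotic functions pass to subrepresentations and multiply under tensor products.
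\end{lem}

\begin{proof}
For $\xi,\eta\in\cH^S$, the number $\la\pi(\tau g\tau^{-1})\xi,\eta\ra$ is the same for all permutations $\tau$ moving the support of $g$ off $S$, because two such conjugates of $g$ are conjugate under $K(I\setminus S)$. So $\pi(\tau g\tau^{-1})$ converges weakly as the support moves to infinity. The limit $\pi^\infty(g)$ is central in $\pi(G)''$, and \eqref{eq:far} says that it is the scalar $\varphi(g)$. In that case $\varphi$ is a matrix coefficient on $G(I\setminus S)$, and \eqref{eq:far}, applied to $\pi(h)\xi$, shows that it is multiplicative. In $\pi_\varphi$ the vectors $\pi_\varphi(h)\Omega$ have finite support, and multiplicativity gives $\pi_\varphi^\infty(g)=\varphi(g)$. The last assertion is clear.
\end{proof}

We shall use the following known fact.

\begin{thm}\label{thm:smooth}
Every spherical function is smooth near the identity on each $G(S)$.
\end{thm}

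For $\chi=1$ this is part of the description of the spherical functions, for which we refer to \cite{Vo76,VK82,Bo83,OO98} in case (B) and to \cite{Pi90,OO06} in case (R). One reduces to $\chi=1$ by multiplying with a character of $G$ and, in case (R), with powers of the determinants of the two diagonal blocks. The latter are spherical (Subsection~\ref{ss:fock}) and do not vanish near~$1$.

\subsection{Smooth vectors}

From now on, $\pi$ denotes a nonzero admissible representation with an asymptotic function $\varphi$. We write $X_{ij}$ also for $d\pi(X_{ij})$.

\begin{prop}\label{prop:smooth}
The space $\cV$ consists of smooth vectors for each $G(S)$ and is $\g$-invariant.
\end{prop}

\begin{proof}
Let $\cV^1\subseteq\cV$ be the $K$-invariant subspace of vectors that are $C^1$ for all $G(S)$.

\textbf{First step.} We show that $W_R\subseteq\cV^1$. Let $\xi\in W_R$, and let $S\supseteq R$ contain at least four further indices of each species. Decompose $\xi=\sum_\rho\xi_\rho$ into $G(S)$-isotypic components. By \eqref{eq:far} and Theorem~\ref{thm:smooth}, $\xi$ is smooth for $G(S\setminus R)$. Hence the numbers
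\[ b_\rho:=\|\xi_\rho\|+\sum_{l,r\in S\setminus R}\|X_{lr}\xi_\rho\| \]
are square summable. It suffices to prove $\|X_{ij}\xi_\rho\|\lesssim b_\rho$ for $i,j\in S$, with constants independent of $\rho$. All vectors $\xi_\rho$ and $X_{ij}\xi_\rho$ lie in a fixed finite set of $K(S)$-types, on which the generators of $K(S)$ are bounded. Moreover, $T_{ij}\xi_\rho=0$ if $i\notin R^-$ and $j\notin R^+$. Below, $l,r\in S\setminus R$ are new indices of the species of $i$ and $j$, respectively.

Let $i\ne j$, $i\notin R^-$ and $j\notin R^+$. From $X_{ij}=[[T_{il},X_{lr}],T_{rj}]$ we get $X_{ij}\xi_\rho=-T_{rj}T_{il}X_{lr}\xi_\rho$, which gives the estimate. For the opposite element,
\[ \|X_{ji}\xi_\rho\|^2=\|X_{ij}\xi_\rho\|^2+\la[X_{ij},X_{ji}]\xi_\rho,\xi_\rho\ra. \]
In case (R) the commutator lies in $\fk$. In case (B) it equals $[T_{ij},X_{ji}]$ and sends $\xi_\rho$ to $T_{ij}X_{ji}\xi_\rho$. In both cases $\|X_{ji}\xi_\rho\|^2\lesssim b_\rho^2+b_\rho\|X_{ji}\xi_\rho\|$, so the estimate holds for $X_{ji}$ too. There remain the cases $i,j\in R^+$ and $i,j\in R^-$. They reduce to the previous ones by $X_{ij}=[T_{il},X_{lj}]+\delta_{ij}X_{ll}$ and $X_{ij}=[X_{ir},T_{rj}]+\delta_{ij}X_{rr}$, respectively.

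\textbf{Second step.} The space $\cV^1$ is invariant under each $P_S$. Indeed, for $\eta\in\cV^1$ the vector $P_S\eta$ is the weak limit of $\kappa(\tau_n)\eta$, where the $\tau_n$ fix $S$ and move the rest of the support of $\eta$ to infinity. For $x\in\g$, the norm $\|d\pi(x)\kappa(\tau_n)\eta\|$ is eventually constant by permutation symmetry. Since generators are closed, $P_S\eta\in\cV^1$.

Given distinct $r_1,\dots,r_d\notin S$ and arbitrary $i_1,\dots,i_d\in S$ of the same species, there is a $k\in K$ whose matrix sends each $e_{r_n}$ to a vector with $S$-component $c\,e_{i_n}$, for some small $c>0$. So \eqref{eq:ko} shows that $\cV$ is spanned by the spaces $P_S\kappa(k)W_R$. Hence $\cV^1=\cV$.

Finally, let $\xi\in\cH_m\cap\cH^S$ have $d$ particles. Then $X_{ij}\xi$ is supported in $S\cup\{i,j\}$, and its $K$-translates involve only torus weights of $\ell^1$-norm at most $d+2$. A nonzero subrepresentation of $\cH_{m'}$ contains a weight whose norm is the number of particles in $m'$. Thus $X_{ij}\xi$ has at most $d+2$ particles. So $\g\cV\subseteq\cV$, and smoothness follows.
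\end{proof}

\section{Extension to a lowest weight representation}\label{sec:ext}

\subsection{The algebra of two projections}

Let $\cD$ be the universal unital $*$-algebra generated by two hermitian idempotents $p_1,p_2$. Put $p_\alpha^+:=p_\alpha$, $p_\alpha^-:=1-p_\alpha$ and $\alpha':=3-\alpha$. The element $t:=(p_1-p_2)^2$ is central, and $1,p_1,p_2,p_1p_2$ span $\cD$ over $\C[t]$. It follows that
\[ p_\alpha^\pm\cD p_\alpha^\pm=\C[t]p_\alpha^\pm,\qquad p_\alpha^+\cD p_\beta^-=\C[t]x_{\alpha\beta},\qquad p_\alpha^\pm p_{\alpha'}^\pm p_\alpha^\pm=(1-t)p_\alpha^\pm, \]
where $x_{\alpha\alpha}:=p_\alpha p_{\alpha'}p_\alpha^-$ and $x_{\alpha\alpha'}:=p_\alpha p_{\alpha'}^-$. These elements satisfy
\[ x_{\alpha\beta}x_{\alpha\beta}^*=w_{\alpha\beta}(t)p_\alpha^+,\quad x_{\alpha\beta}^*x_{\alpha\beta}=w_{\alpha\beta}(t)p_\beta^-,\qquad w_{\alpha\alpha}=t(1-t),\quad w_{\alpha\alpha'}=t. \]
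For $i\in I_\alpha$ we also write $p_i^\pm$ for $p_\alpha^\pm$. We embed $\g$ into the Lie algebra $\gl_I(\cD)$ of finite matrices over $\cD$, by $x\mapsto x\cdot1$ in case (R) and by $(x,x')\mapsto xp_2^++x'p_2^-$ in case (B).

\subsection{The Extension Theorem}

\begin{thm}\textsc{(Extension Theorem)}\label{thm:ext}
There is a linear map $E\colon ae_{ij}\mapsto E_{ij}(a)$ from $\gl_I(\cD)$ to operators on $\cV$ such that $E_{ij}(a)^*=E_{ji}(a^*)$ and
\begin{equation}\label{eq:rel}
[E_{ij}(a),E_{kl}(b)]=\delta_{jk}E_{il}(ab)-\delta_{li}E_{kj}(ba)+\delta_{jk}\delta_{li}\psi_{ij}(a,b).
\end{equation}
The scalar $\psi_{ij}(a,b)$ depends only on $a,b,\varphi$ and the species of $i,j$. Moreover, $E_{ij}(p_\alpha^\pm)=T^\pm_{ij}$ for $i,j\in I_\alpha$, and $d\pi(x)-E(x)$ is a scalar for $x\in\g$.
\end{thm}

\begin{proof}
\textbf{First step.} By a \emph{field of type $(\alpha,\beta)$} we mean a family $A=(A_{ij})$, $i\in I_\alpha$, $j\in I_\beta$, $i\neq j$, of operators on $\cV$ with formal adjoints, which is equivariant under permutations and satisfies
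\[ [T_{ij},A_{jl}]=A_{il},\qquad [A_{ij},T_{jl}]=A_{il} \]
for distinct $i,j,l$ whenever the left hand sides are defined. Two fields $A,B$ are \emph{local} if $[A_{ij},B_{kl}]=0$ whenever $j\neq k$ and $l\neq i$.

The \emph{basic fields} are $T^+$ on each $I_\alpha$ and the off-diagonal entries of $d\pi$. The latter form four fields $(d\pi(e_{ij}))$ in case (R), and the fields $T$ and $X$ in case (B). Any two basic fields are local. This needs proof only for $T^+$ and a field $B$ coming from $\g$. For new indices $m,r$ we have $T^+_{ij}=[T_{im},[T^+_{mr},T_{rj}]]$. If $j\ne k$ and $l\neq i$, then $T_{im}$ and $T_{rj}$ commute with $B_{kl}$ by the relations of $\g$. So does $T^+_{mr}$, by \eqref{eq:bicomm} with $k,l\notin J$ and because $B_{kl}$ has a formal adjoint.

For local fields of types $(\alpha,\beta)$ and $(\beta,\gamma)$ we define
\[ (AB)_{il}:=[A_{ij},B_{jl}],\qquad j\in I_\beta\setminus\{i,l\}. \]
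This is independent of $j$, since $[A_{ij},B_{j'l}]=0$ for $j'\neq j$ gives
\[ [A_{ij'},B_{j'l}]=[[A_{ij},T_{jj'}],B_{j'l}]=[A_{ij},[T_{jj'},B_{j'l}]]=[A_{ij},B_{jl}]. \]
Choosing $j$ to be a new index, we see that $AB$ is a field, local with every field that is local with both $A$ and $B$. For mutually local fields and distinct indices, $[[A_{ij},B_{jk}],C_{kl}]=[A_{ij},[B_{jk},C_{kl}]]$. So the basic fields generate an associative algebra of mutually local fields, in which products of non-matching types are zero and $T$ is the unit.

In case (B), the fields $T^+$ and $X$ are idempotents, and we obtain a homomorphism from $\cD$ with $p_1\mapsto T^+$ and $p_2\mapsto X$. In case (R), the four fields from $\g$ are matrix units and the two fields $T^+$ are idempotents in the diagonal corners. We obtain a homomorphism from $M_2(\cD)$ which sends $p_\alpha$, placed in the $\alpha$-th diagonal corner, to $T^+$ on $I_\alpha$. This defines $E_{ij}(a)$ for $i\neq j$. The formula for adjoints holds, and so does \eqref{eq:rel} for off-diagonal operators with $(k,l)\neq(j,i)$. By locality, $E_{ij}(a)$ commutes with $T_{kl}$ for distinct $k,l\notin\{i,j\}$, so it maps $\cV\cap\cH^S$ into $\cH^{S\cup\{i,j\}}$.

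\textbf{Second step.} For $i\neq j$ of the same species put $D_{ij}(a):=[E_{ij}(a),T_{ji}]$. Inserting $E_{il}(a)=[E_{ij}(a),T_{jl}]$ yields $D_{il}=D_{ij}-D_{lj}$. Hence $D_{ij}=-D_{ji}$ and $D_{ij}(a)^*=D_{ij}(a^*)$. Define $E_{ii}(a)\xi:=P_SD_{ij}(a)\xi$, where $S\ni i$ supports $\xi$ and $j\notin S$. Equivalently,
\[ \la E_{ii}(a)\xi,\eta\ra=\la D_{ij}(a)\xi,\eta\ra\quad\text{for all but finitely many }j. \]
Then $D_{ij}(a)=E_{ii}(a)-E_{jj}(a)$. If $i$ lies outside the supports of $\xi$ and $\eta$, the transposition $(i\,j)$ shows that $\la E_{ii}(a)\xi,\eta\ra=0$. For $k\neq l$ and $j\notin\{k,l\}$, the Jacobi identity gives
\[ [D_{ij}(a),E_{kl}(b)]=\delta_{ik}E_{il}(ab)-\delta_{il}E_{ki}(ba). \]
So \eqref{eq:rel} holds for one diagonal and one off-diagonal operator. It also follows that $E_{ii}(p_i^\pm)=T^\pm_{ii}$. By \eqref{eq:far}, $d\pi(x)-E(x)$ is a scalar for diagonal $x\in\g$.

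\textbf{Third step.} For $i\neq j$ consider
\[ Z:=[E_{ij}(a),E_{ji}(b)]-E_{ii}(ab)+E_{jj}(ba). \]
By the relations proved so far, $Z$ commutes with each off-diagonal $E_{kl}(c)$ with $\{k,l\}\neq\{i,j\}$, hence with all $T_{kl}$, $k\neq l$. So it commutes with even permutations and depends on $i,j$ only through their species. Given $\xi,\eta\in\cV\cap\cH^S$, we may therefore take $i,j\notin S$. By \eqref{eq:far}, the representation of $G(I\setminus S)$ generated by $\cH^S$ is a multiple of the GNS representation of $\varphi|_{G(I\setminus S)}$. By construction and \eqref{eq:bicomm}, intertwiners for this group also intertwine the $E_{kl}(c)$ with $k,l\notin S$. Thus $\la Z\xi,\eta\ra=\psi_{ij}(a,b)\la\xi,\eta\ra$, where
\begin{equation}\label{eq:psi}
\psi_{ij}(a,b):=\la[E_{ij}(a),E_{ji}(b)]\Omega,\Omega\ra
\end{equation}
is computed in $\pi_\varphi$.

Finally, $E_{jj}(b)$ commutes with $D_{im}(a)$ for $j\notin\{i,m\}$, hence with $E_{ii}(a)$. For $m\neq i$ of the same species it follows that
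\[ [E_{ii}(a),E_{ii}(b)]=[E_{ii}(a),D_{im}(b)]=D_{im}(ab)-[E_{im}(b),E_{mi}(a)]=E_{ii}([a,b])+\psi_{im}(a,b). \]
This is the remaining case of \eqref{eq:rel}.
\end{proof}

The construction shows that the operators $E_{ij}(a)$ commute with intertwiners, add under tensor products, and do not change when $\pi$ is multiplied by a character of $G$. Consequently $\psi$ is additive under tensor products.

\subsection{The grading}

Let $a\in p_i^\eps\cD p_j^\delta$ with $i\neq j$. By \eqref{eq:rel}, $E_{ij}(a)$ changes $n_i^\eps$ by $\eps$ and $n_j^\delta$ by $-\delta$. Thus $p_i^+\cD p_j^-$ creates a pair, $p_i^-\cD p_j^+$ annihilates a pair, $p_i^+\cD p_j^+$ moves a positive particle from $j$ to $i$, and $p_i^-\cD p_j^-$ moves a negative particle from $i$ to $j$. Only creation operators act non-trivially on $\Omega$. By \eqref{eq:psi}, $\psi$ therefore pairs only creation with annihilation operators, and the same rules hold for $i=j$.

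We give a particle of species $\alpha$ the \emph{energy} $\alpha$. Then the above operator $E_{ij}(a)$, with $i\in I_\alpha$ and $j\in I_\beta$, changes the total energy by $\eps\alpha-\delta\beta$. The Lie algebra $\fL:=\C1+E(\gl_I(\cD))$ accordingly decomposes as $\fL^-\oplus\fL^0\oplus\fL^+$. Here $\fL^0$ is spanned by $1$ and the $E_{ij}(f(t)p^\pm_\alpha)$ with $i,j\in I_\alpha$. The subalgebra $\fL^-$ is spanned by the annihilation operators and the moves from species $2$ to species~$1$.

\begin{lem}\label{lem:dots}
Let $f\in\C[t]$ and $\xi\in\cV$.
\begin{itemize}
\item[\rm(a)] If $n_r^\pm\xi=0$, then $E_{rr}(fp_r^\pm)\xi=0$.
\item[\rm(b)] Let $n_r^\pm\xi=\xi$ and put $t_r:=\pm E_{rr}(tp_r^\pm)$. For $l$ of the species of $r$ we have $E_{lr}(fp_r^+)\xi=T^+_{lr}f(t_r)\xi$, respectively $E_{rl}(fp_r^-)\xi=T^-_{rl}f(t_r)\xi$.
\item[\rm(c)] Let $n_r^\pm\xi=\xi$ and $n_l^\pm\xi=0$, where $l,r$ have different species. Then $Q:=E_{lr}(p_l^+p_r^+)$, respectively $Q:=E_{rl}(p_r^-p_l^-)$, satisfies $Q^*Q\xi=(1-t_r)\xi$.
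\end{itemize}
\end{lem}

\begin{proof}
We treat the sign $+$, the other one being symmetric, and abbreviate $fp_r^+$ by $f$.

(a) For $j$ outside the support of $\xi$, the operator $E_{rr}(f)-E_{jj}(f)=[E_{rj}(f),T^+_{jr}]$ kills $\xi$. As $j\to\infty$, $E_{jj}(f)\xi$ tends weakly to $0$.

(b) For $l\neq r$, part (a) gives $E_{lr}(f)\xi=[T^+_{lr},E_{rr}(f)]\xi=T^+_{lr}E_{rr}(f)\xi$. For $l$ outside the support we deduce
\[ E_{rr}(fg)\xi=E_{rl}(f)E_{lr}(g)\xi=[E_{rl}(f),T^+_{lr}]E_{rr}(g)\xi=E_{rr}(f)E_{rr}(g)\xi. \]
Hence $E_{rr}(f)\xi=f(t_r)\xi$.

(c) We have $Q^*\xi=0$ and $[Q^*,Q]=E_{rr}((1-t)p_r^+)-E_{ll}((1-t)p_l^+)$.
\end{proof}

In particular, $W_R$ carries commuting bounded selfadjoint operators $t_r$, $r\in R$, which are permuted by $\fS_R$. By a \emph{module structure} on a subspace of $W_R$ we always mean the joint action of the $t_r$ and $\fS_R$.

\section{Consequences of unitarity}\label{sec:pos}

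\subsection{The parameter of a spherical function}

We work in $\pi_\varphi$. Let $i\in I_\alpha$ and $j\in I_\beta$ be distinct. Both $t_i$ and $t_j$ act on $E_{ij}(f(t)x_{\alpha\beta})\Omega$ by multiplying $f$ by $t$. Let $\nu_{\alpha\beta}$ be the spectral measure of $t_i$ for the vector $E_{ij}(x_{\alpha\beta})\Omega$. It is a compactly supported measure on $\R$ with
\[ \|E_{ij}(f(t)x_{\alpha\beta})\Omega\|^2=\int|f|^2\,d\nu_{\alpha\beta}. \]
By \eqref{eq:psi}, these measures and $\psi$ determine each other. We have $x_{11}=(p_1p_2)x_{21}=-x_{12}(p_2^-p_1^-)$ and $x_{22}=(p_2p_1)x_{12}$. So in case (R), Lemma~\ref{lem:dots}(c) gives
\begin{equation}\label{eq:nu}
\nu_{11}=\nu_{22}=(1-t)\nu_{12}=(1-t)\nu_{21}.
\end{equation}
In particular, these measures are supported in $(-\infty,1]$.

\begin{defn}\label{def:colour}
We define a set $\cC$ of \emph{colors}, a set $Y$ of \emph{degenerate points} and a polynomial $w$ as follows:
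\begin{align*}
\text{(R)}&\quad \cC:=\{y\in\R: y<1,\ y\neq0\}\cup\{1_{12},1_{21}\},&&Y:=\{0\},&&w:=t;\\
\text{(B)}&\quad \cC:=\R\setminus\{0,1\},&&Y:=\{0,1\},&&w:=t(1-t).
\end{align*}
Each $c\in\cC\cup Y$ has a position $y_c\in\R$ and a pair of species $(\alpha_c,\beta_c)$. For $c=1_{\alpha\beta}$ these are $1$ and $(\alpha,\beta)$. Otherwise they are $c$ and $(1,1)$. A color is \emph{fermionic} if $\eps_c:=\sgn w(y_c)=1$ and \emph{bosonic} if $\eps_c=-1$.

A \emph{parameter} is a pair $\omega=(k,\gamma)$ of functions $k\colon\cC\to\N_0$ and $\gamma\colon Y\to[0,\infty)$ with $\sum_ck(c)|w(y_c)|<\infty$. We say that $\varphi$ \emph{has the parameter} $\omega$ if the formula
\begin{equation}\label{eq:param}
\nu=\sum_{d\in Y}\gamma(d)\delta_d+\sum_{c}k(c)|w(y_c)|\delta_{y_c}
\end{equation}
holds for $\nu=\nu_{11}$ in case (B). In case (R) we require it for $\nu=\nu_{12}$ with the color $1_{21}$ omitted, and for $\nu=\nu_{21}$ with $1_{12}$ omitted.
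\end{defn}

\begin{prop}\label{prop:param}
Every spherical function $\varphi$ has a parameter. Each moment of the measures $\nu_{\alpha\beta}$ is of the form $\la d\pi_\varphi(u)\Omega,\Omega\ra$, where $u$ is an element of the enveloping algebra of $\g$ that does not depend on $\varphi$.
\end{prop}

\begin{proof}
Let $(\alpha,\beta)=(1,1)$ in case (B) and $\alpha\ne\beta$ in case (R), so that $w_{\alpha\beta}=w$. Write $x=x_{\alpha\beta}$ and $\nu=\nu_{\alpha\beta}$. Choose distinct indices $i_1,\dots,i_n\in I_\alpha$ and $j_1,\dots,j_n\in I_\beta$. The operators $B_{rs}(f):=E_{i_rj_s}(f(t)x)$ commute. If $\zeta$ has no particles at $i_1$ and $j_1$, then \eqref{eq:rel} gives, for $r,s\neq1$,
\[ B_{11}(g)^*B_{11}(f)\zeta=\Big(\int f\bar g\,d\nu\Big)\zeta,\qquad B_{11}(g)^*B_{1s}(f)B_{r1}(f')\zeta=-B_{rs}(ff'\bar gw)\zeta. \]
By induction we obtain, for $\tau\in\fS_n$,
\begin{equation}\label{eq:cycle}
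\Big\la\prod_rB_{r\tau(r)}(f_r)\Omega,\prod_rB_{rr}(g_r)\Omega\Big\ra=\prod_{z}\int(-w)^{|z|-1}\prod_{r\in z}f_r\bar g_r\,d\nu,
\end{equation}
where $z$ runs through the cycles of $\tau$.

Let $A$ be a relatively compact Borel subset of a connected component of $\{w\neq0\}$, and put $a:=\int_A|w|^{-1}d\nu$. Let $\theta$ be the trivial character of $\fS_n$ if $w>0$ on $A$, and the sign character otherwise. We compute $\|\sum_\tau\theta(\tau)\prod_rB_{r\tau(r)}(f)\Omega\|^2$ by \eqref{eq:cycle} and let the polynomial $f$ tend boundedly and $\nu$-almost everywhere to $1_A|w|^{-1/2}$. The result is
\[ 0\le n!\sum_{\tau\in\fS_n}\sgn(\tau)\,a^{\#\text{cycles of }\tau}=n!\,a(a-1)\cdots(a-n+1). \]
Since $n$ is arbitrary, $a\in\N_0$. So on $\{w\neq0\}$ the measure $|w|^{-1}\nu$ is a sum of atoms with integral masses. Together with \eqref{eq:nu}, this proves the first assertion.

Now take $f_r=g_r=1$ and let $\tau$ be an $n$-cycle. In \eqref{eq:cycle}, each $B_{rs}(1)$ acts on a vector without particles at $i_r$ and $j_s$, so it may be replaced by $X_{i_rj_s}$. This expresses $\int w^{n-1}d\nu$ in the required form, which suffices in case (R). In case (B) we also insert $X_{i_1i_1}-X_{ll}$, with a new index $l$. Since $p_1p_2p_1=(1-t)p_1$, this yields $\int(1-t)w^{n-1}d\nu$. The polynomials $w^{n-1}$ and $(1-t)w^{n-1}$ span $\C[t]$.
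\end{proof}

\subsection{Primitive vectors}

A vector of $\cV$ is called \emph{primitive} if it is killed by $\fL^-$. The primitive vectors are invariant under $K$ and $\fL^0$.

\begin{defn}
A \emph{diagram} $\Lambda$ assigns to each $c\in\cC\cup Y$ a pair of partitions $(\lambda_c,\mu_c)$, almost all of them empty. It is \emph{allowed} for $\omega=(k,\gamma)$ if the lengths satisfy
\begin{equation}\label{eq:allowed}
\ell(\lambda_c)+\ell(\mu_c)\le k(c)\qquad\text{for all }c\in\cC.
\end{equation}
Choose disjoint sets $R_c^+\subseteq I_{\alpha_c}$ and $R_c^-\subseteq I_{\beta_c}$ of sizes $|\lambda_c|$ and $|\mu_c|$, and put $R^\pm:=\bigcup_cR_c^\pm$. Let $t_r$ act as $y_c$ for $r\in R_c^\pm$. Let $\fS(R_c^+)\times\fS(R_c^-)$ act by the Specht module $[\lambda_c]\otimes[\mu_c]$, twisted by the sign character if $c$ is fermionic. Inducing the tensor product of these modules to $\fS_R$, we obtain a module $W_\Lambda$.
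\end{defn}

By Clifford theory the $W_\Lambda$ are irreducible and pairwise inequivalent. Condition \eqref{eq:allowed} says that $(\lambda_c,0,\dots,0,-\mu_c)$, with $\mu_c$ in reverse order, is a highest weight of $\U(k(c))$.

\begin{prop}\label{prop:prim}
Let $\omega$ be the parameter of $\varphi$. Then some $W_R\subseteq\cH$ contains a primitive submodule isomorphic to $W_\Lambda$, where $\Lambda$ is allowed for $\omega$.
\end{prop}

\begin{proof}
Choose $R$ of minimal energy with $W_R\neq0$. Then $W_R$ is primitive.

\textbf{First step.} Fix $\alpha,\beta$ and subsets $R'\subseteq R^+\cap I_\alpha$ and $R''\subseteq R^-\cap I_\beta$. Suppose that $\xi\in W_R$ is symmetric ($\eps=1$) or antisymmetric ($\eps=-1$) under $\fS(R')\times\fS(R'')$. We claim that, for all polynomials $f$,
\begin{equation}\label{eq:ineq}
\eps\sum_{r\in R'\cup R''}\la(|f|^2w_{\alpha\beta})(t_r)\xi,\xi\ra\le\|\xi\|^2\int|f|^2\,d\nu_{\alpha\beta}.
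\end{equation}
Take new indices $i\in I_\alpha$ and $j\in I_\beta$, and put $a:=f(t)x_{\alpha\beta}$ and $\eta:=E_{ij}(a)\xi$. Since $\xi$ is primitive, $\|\eta\|^2$ is the right hand side of \eqref{eq:ineq}. Write $(i\,r)$ for the action of a transposition through $\kappa$. For $r\in R'$ we have $(i\,r)\eta=E_{rj}(a)(i\,r)\xi$. So \eqref{eq:rel} and Lemma~\ref{lem:dots}(b) give
\[ \la(i\,r)\eta,\eta\ra=-\la E_{ri}(aa^*)(i\,r)\xi,\xi\ra=-\la(|f|^2w_{\alpha\beta})(t_r)\xi,\xi\ra. \]
Similarly $\la(j\,s)\eta,\eta\ra=-\la(|f|^2w_{\alpha\beta})(t_s)\xi,\xi\ra$ for $s\in R''$. Finally $\la(i\,r)(j\,s)\eta,\eta\ra=0$, because $E_{ji}(a^*)$ commutes with $E_{rs}(a)$ and kills primitive vectors. The vector
\[ \Big(1+\eps\sum_{r\in R'}(i\,r)\Big)\Big(1+\eps\sum_{s\in R''}(j\,s)\Big)\eta \]
is a positive multiple of the orthogonal projection of $\eta$ onto the (anti)symmetric vectors for $\fS(R'\cup\{i\})\times\fS(R''\cup\{j\})$. Its inner product with $\eta$ is therefore non-negative, which is \eqref{eq:ineq}. By the Weierstrass Theorem, \eqref{eq:ineq} is an inequality between measures.

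\textbf{Second step.} If $r\in R$ has species $2$, then the operator $Q$ of Lemma~\ref{lem:dots}(c) lies in $\fL^-$. So $t_r=1$ on $W_R$. If $r$ has species $1$, we apply \eqref{eq:ineq} with $\alpha=\beta=1$, $R'\cup R''=\{r\}$ and both signs $\eps$. It shows that the spectral measures of $t_r$ are concentrated on the countable set consisting of $0$, $1$ and the atoms of $\nu_{11}$. Hence the $t_r$ have a joint eigenvector, and $W_R$ contains a finite dimensional irreducible submodule. Each combination of species, sign and eigenvalue that can occur belongs to exactly one $c\in\cC\cup Y$. So this submodule is some $W_\Lambda$.

For $c\in\cC$, it contains a vector $\xi\ne0$ with $t_r\xi=y_c\xi$ for $r\in R_c^\pm$ which has the symmetry $\eps_c$ in $\ell(\lambda_c)$ indices of $R_c^+$ and in $\ell(\mu_c)$ indices of $R_c^-$. We evaluate \eqref{eq:ineq} at the point $y_c$, with $(\alpha,\beta)=(\alpha_c,\beta_c)$:
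\[ \big(\ell(\lambda_c)+\ell(\mu_c)\big)|w_{\alpha\beta}(y_c)|\le\nu_{\alpha\beta}(\{y_c\})=k(c)|w_{\alpha\beta}(y_c)|. \]
Here we used $\sgn w_{\alpha\beta}(y_c)=\eps_c$, together with \eqref{eq:nu} and \eqref{eq:param}. This is \eqref{eq:allowed}.
\end{proof}

\begin{prop}\label{prop:unique}
Let $W\subseteq W_R$ be a primitive submodule, and let $\cU$ be the space generated from $W$ by the operators $T^\pm_{ij}$.
\begin{itemize}
\item[\rm(a)] $\cU$ is $\fL^0$-invariant and primitive, and $\cU\cap W_R=W$. The $\fL$-module generated by $W$ is spanned by $\cU$ and its images under products of elements of $\fL^+$.
\item[\rm(b)] For $\xi\in W$ and $x_1,\dots,x_n\in\gl_I(\cD)$, the number $\la E(x_1)\cdots E(x_n)\xi,\xi\ra$ is determined by $\psi$ and the unitary module structure of $W$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:ko} and Schur--Weyl duality, $\cU$ is the space of finite tensors with coefficients in $W\subseteq M_m$. Its inner product and the action of the $T^\pm_{ij}$ are thus determined by the action of $\fS_R$ on $W$. The spaces $\fL^0$ and $\fL^-$ are stable under brackets with the $T^\pm_{ij}$. So $\cU$ is primitive, and Lemma~\ref{lem:dots}(b) shows that $\fL^0$ preserves $\cU$ and acts by formulas involving only the $T^\pm_{ij}$ and the $t_r$.

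Using \eqref{eq:rel}, any product can be reordered into a sum of products with factors from $\fL^+$ on the left, $\fL^0$ in the middle and $\fL^-$ on the right. The coefficients are polynomials in the values of $\psi$. This proves (a). It also proves (b), since only the products of factors from $\fL^0$ contribute to the inner product.
\end{proof}

\section{The Classification Theorem}\label{sec:class}

\subsection{Fock representations}\label{ss:fock}

To each color $c$ we attach a $\cD$-module $C$ with an invariant hermitian form. For $c=1_{\alpha\beta}$ we take $C=\C$ with $p_\alpha=1$ and $p_\beta=0$. For a real color $y$ we take $C=\C^2$ with the form $\operatorname{diag}(1,\eps_y)$ and
\[ p_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad p_2=\begin{pmatrix}1-y&s\\ \eps_y s&y\end{pmatrix},\qquad s:=|y(1-y)|^{1/2}. \]
In both cases $t$ acts as $y_c$. Then $\gl_I(\cD)$ acts on $\bigoplus_{i\in I}C$, and $G$ acts on it by isometries. The form is positive definite on $C^+:=\bigoplus_ip_i^+C$ and definite of sign $\eps_c$ on $C^-:=\bigoplus_ip_i^-C$. Let $\cF_c$ be the fermionic or bosonic Fock space over $C^+\oplus\overline{C^-}$, according to the type of $c$.

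We recall the standard facts on the spin and oscillator representations \cite{KV78,Ho89}. For finite $S$, the isometry group of $\bigoplus_{i\in S}C$ acts unitarily on $\cF_c$, compatibly with enlarging $S$. Its Lie algebra acts by normally ordered quadratic operators plus constants. The vectors with finitely many particles and finite support are analytic. The vacuum coefficient is $\det(P^-gP^-)^{\eps_c}$, where $P^-$ is the projection onto $C^-$.

So $\cF_c$ is an admissible representation of $G$ whose asymptotic function is its vacuum coefficient. After multiplying by a character of $G$, this function is the following $\varphi_c$. In case (R), with $g=(g_{\alpha\beta})$ in block form and $h:=g_{12}g_{12}^*$,
\[ \varphi_y(g)=\det(1-yh)^{\eps_y},\qquad\varphi_{1_{12}}(g)=\det g_{22},\qquad\varphi_{1_{21}}(g)=\det g_{11}. \]
Indeed, by $K$-equivariance it suffices to consider plane rotations, for which the first formula reads $\cos^2\vartheta+(1-y)\sin^2\vartheta=1-y\sin^2\vartheta$. In case (B) the vacuum coefficient at $(u,v)$ is $\det(yu+(1-y)v)^{\eps_y}$, and with $h:=v^{-1}u$ we take
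\[ \varphi_y=\det(1+y(h-1))^{\eps_y}\ \ (y\le\tfrac12),\qquad\varphi_y=\det(1+(1-y)(h^{-1}-1))^{\eps_y}\ \ (y>\tfrac12). \]

The normally ordered quadratic operators attached to $\gl_I(\cD)$ satisfy the relations \eqref{eq:rel} and extend the basic fields. Hence they are the $E_{ij}(a)$. It follows that all $t_r$ act as $y_c$, and that the parameter of $\varphi_c$ is given by $k=\delta_c$ and $\gamma=0$.

For a parameter $\omega=(k,\gamma)$ we put
\[ \varphi_\omega:=e^{q}\prod_{c\in\cC}\varphi_c^{k(c)},\qquad q:=\begin{cases}-\gamma(0)\tr h&\text{in case (R)},\\ \gamma(0)\tr(h-1)+\gamma(1)\tr(h^{-1}-1)&\text{in case (B)}.\end{cases} \]

\begin{lem}\label{lem:sph}
The function $\varphi_\omega$ is spherical, analytic on each $G(S)$, and has the parameter $\omega$.
\end{lem}

\begin{proof}
If $\gamma=0$ and $k$ has finite support, this follows from the additivity of $\psi$. In general, define $\omega_n$ by keeping the first $n$ colors in the support of $k$ and replacing each $\gamma(d)>0$ by $n$ copies of the color in $(0,1)$ at distance $\gamma(d)/n$ from $d$. Since $\sum_ck(c)|w(y_c)|<\infty$, we have $\varphi_{\omega_n}\to\varphi_\omega$ uniformly on a complex neighborhood of each $G(S)$. So $\varphi_\omega$ is spherical and analytic. The measures \eqref{eq:param} for $\omega_n$ converge in all moments to those for $\omega$. Now apply the second assertion of Proposition~\ref{prop:param}.
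\end{proof}

We write $\pi_\omega$ for the GNS representation of $\varphi_\omega$.

\subsection{Construction of the representations}

For $d\in Y$ we define representations $V_d^+$ on $\ell^2(I)$ and $V_d^-$ on its conjugate. In case (R) these are the defining representation and its conjugate. In case (B), $(u,v)$ acts on $V_0^+,V_0^-,V_1^+,V_1^-$ by $u,\bar v,v,\bar u$, respectively. These representations have asymptotic function $1$. On them $\cD$ acts through a character with $t=d$, and all creation and annihilation operators vanish.

Let $\Lambda$ be allowed for $\omega=(k,\gamma)$. Let $\cC_\Lambda$ be the finite set of colors for which $\lambda_c$ or $\mu_c$ is nonempty, and let $\omega^\circ$ be obtained from $\omega$ by setting $k$ equal to $0$ on $\cC_\Lambda$. The representation
\begin{equation}\label{eq:model}
\pi_{\omega^\circ}\otimes\bigotimes_{c\in\cC_\Lambda}\cF_c^{\otimes k(c)}\otimes\bigotimes_{d\in Y}(V_d^+)^{\otimes|\lambda_d|}\otimes(V_d^-)^{\otimes|\mu_d|}
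\end{equation}
has the asymptotic function $\varphi_\omega$.

\begin{lem}\label{lem:model}
The representation \eqref{eq:model} contains a primitive copy of $W_\Lambda$ consisting of analytic vectors.
\end{lem}

\begin{proof}
Let $c\in\cC_\Lambda$. We identify $\cF_c^{\otimes k(c)}$ with the Fock space attached to $C\otimes\C^{k(c)}$. Its subspace $W_{R_c^+\sqcup R_c^-}$ is
\[ (\C^{k(c)})^{\otimes|\lambda_c|}\otimes(\overline{\C^{k(c)}})^{\otimes|\mu_c|}. \]
Permutations act by permuting the factors, with a sign in the fermionic case. Annihilation operators act by multiples of contractions. Moves from species $2$ to species $1$ act as zero: either there are no particles of species $2$, or $c=1_{\alpha\beta}$ and $p_1^\pm\cD p_2^\pm$ kills $C$.

By \eqref{eq:allowed} there are orthogonal subspaces $A,B\subseteq\C^{k(c)}$ of dimensions $\ell(\lambda_c)$ and $\ell(\mu_c)$. The space $A^{\otimes|\lambda_c|}\otimes\bar B^{\otimes|\mu_c|}$ is then primitive, and it contains $[\lambda_c]\otimes[\mu_c]$ by Schur--Weyl duality. For $d\in Y$, the subspace $W_{R_d^+\sqcup R_d^-}$ of the corresponding factor of \eqref{eq:model} is primitive and carries the regular representation of $\fS(R_d^+)\times\fS(R_d^-)$.

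We take the tensor product of these Specht modules with $\Omega$. Since the $E_{ij}(a)$ are additive, it is primitive, and its $\fS_R$-translates span a copy of $W_\Lambda$. All the factors consist of analytic vectors.
\end{proof}

We write $\Pi(\omega,\Lambda)$ for the subrepresentation of \eqref{eq:model} generated by this copy of $W_\Lambda$. Thus $\Pi(\omega,\emptyset)=\pi_\omega$.

\subsection{The classification}

\begin{thm}\textsc{(Classification Theorem)}\label{thm:class}
Let $(G,K)$ be one of the pairs {\rm(R)} and {\rm(B)}.
\begin{itemize}
\item[\rm(a)] The assignment $(\delta,\omega,\Lambda)\mapsto\delta\otimes\Pi(\omega,\Lambda)$ is a bijection from the set of triples consisting of a character $\delta$ of $G$, a parameter $\omega$ and a diagram $\Lambda$ allowed for $\omega$, onto the set of equivalence classes of irreducible admissible representations.
\item[\rm(b)] Every admissible representation with an asymptotic function is a direct sum of irreducible ones. In particular, every admissible factor representation is of type~{\rm I}.
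\end{itemize}
\end{thm}

\begin{proof}
\textbf{First step.} We prove irreducibility and inequivalence. Since $W_\Lambda$ consists of analytic vectors, the $\g$-module it generates is dense in $\Pi(\omega,\Lambda)$. The operators $E_{ij}(a)$ preserve subrepresentations, so the $\fL$-module generated by $W_\Lambda$ is a dense subspace as well. By Proposition~\ref{prop:unique}(a), the space of lowest energy is the closure of $\cU$, it contains all primitive vectors, and its intersection with $W_R$ is $W_\Lambda$. An operator in the commutant therefore restricts to an endomorphism of the irreducible module $W_\Lambda$. So it is a scalar, and $\Pi(\omega,\Lambda)$ is irreducible.

The asymptotic function of $\delta\otimes\Pi(\omega,\Lambda)$ is $\delta\varphi_\omega$, and its parameter is $\omega$. Hence it determines $\omega$, and then $\delta$. The space of lowest energy determines $\Lambda$.

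\textbf{Second step.} Let $\pi\neq0$ be admissible with asymptotic function $\varphi$. By Proposition~\ref{prop:param}, $\varphi$ has a parameter $\omega$. By Proposition~\ref{prop:prim}, $\pi$ contains a primitive copy of $W_\Lambda$ for some allowed $\Lambda$. Let $\xi$ be a unit vector in it, and let $\xi'$ be the corresponding vector of $\pi':=\Pi(\omega,\Lambda)$. The two representations have the same cocycle $\psi$. By Proposition~\ref{prop:unique}(b),
\begin{equation}\label{eq:same}
\la E(x_1)\cdots E(x_n)\xi,\xi\ra=\la E'(x_1)\cdots E'(x_n)\xi',\xi'\ra\quad\text{for }x_1,\dots,x_n\in\gl_I(\cD).
\end{equation}
On $\g$ we have $d\pi=E+z$ and $d\pi'=E'+z'$ with linear functionals $z,z'$. Since $d\pi$ and $d\pi'$ are Lie algebra representations, \eqref{eq:rel} shows that $z$ and $z'$ agree on commutators. So $z-z'$ is a character of $\g$.

As $\xi'$ is analytic, \eqref{eq:same} implies that $\xi$ is analytic, and that
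\[ \la\pi(\exp x)\xi,\xi\ra=e^{(z-z')(x)}\la\pi'(\exp x)\xi',\xi'\ra \]
for all $x$ in the real Lie algebra of $G$. In particular, $e^{(z-z')(x)}=1$ whenever $\exp x=1$. The groups $G(S)$ are compact and connected. Hence $z-z'$ integrates to a character $\delta$ of $G$, and the positive definite functions of $\xi$ in $\pi$ and of $\xi'$ in $\delta\otimes\pi'$ coincide. Thus $\pi$ contains $\delta\otimes\Pi(\omega,\Lambda)$.

The same applies to every nonzero subrepresentation of $\pi$. With Lemma~\ref{lem:asym} and Zorn's Lemma, this proves (b) and the surjectivity in (a).
\end{proof}

\section{Multiplicity free tensor products and examples}\label{sec:mf}

\subsection{Tensor products}

By Lemma~\ref{lem:asym} and Theorem~\ref{thm:class}(b), the tensor product of two irreducible admissible representations always decomposes discretely. Theorem~\ref{thm:class}(a) also shows that the representations $\pi_\varphi$, $\varphi$ spherical, are the $\delta\otimes\pi_\omega$: the primitive vector $\Omega$ forces $\Lambda=\emptyset$. For these we have the following result.

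\begin{thm}\textsc{(Multiplicity One Theorem)}\label{thm:mf}
For any two parameters $\omega$ and $\omega'$, the representation $\pi_\omega\otimes\pi_{\omega'}$ is multiplicity free. It is a direct sum of pairwise inequivalent representations $\Pi(\omega+\omega',\Lambda)$ with $\lambda_c=\mu_c$ for all $c$.
\end{thm}

\begin{proof}
The asymptotic function is $\varphi_\omega\varphi_{\omega'}=\varphi_{\omega+\omega'}$, so the summands are of the form $\Pi(\omega+\omega',\Lambda)$. By the first step of the preceding proof, the multiplicity of such a summand is the multiplicity of $W_\Lambda$ in the space of primitive vectors in $W_R$.

\textbf{First step.} The projection onto $\cH_{\varphi_\omega}\otimes\Omega'$ is injective on primitive vectors. To see this, let $\zeta\neq0$ be primitive, and let $\zeta_0$ be its nonzero component of least energy in the second factor. For homogeneous $a\in\fL^-$, the component of $(a\otimes1+1\otimes a)\zeta=0$ of least possible energy in the second factor is $(1\otimes a)\zeta_0$. So $\zeta_0$ is primitive in the second factor, and therefore lies in $\cH_{\varphi_\omega}\otimes\Omega'$. The projection commutes with $\fS_R$ and the $t_r$. Hence the multiplicity in question is at most that of $W_\Lambda$ in the space $W_R$ of $\pi_\omega$.

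\textbf{Second step.} In $\pi_\omega$, moves kill $\Omega$. So by Proposition~\ref{prop:unique}(a), $W_R$ is the closed span of the vectors
\[ \prod_{r\in R^+}E_{r\,b(r)}\big(f_r(t)x_{\alpha\beta}\big)\Omega, \]
where $b\colon R^+\to R^-$ is a bijection and $\alpha,\beta$ are the species of $r$ and $b(r)$. Both $t_r$ and $t_{b(r)}$ multiply $f_r$ by $t$. We project onto the joint eigenspace on which $t_r=y_c$ for all $c$ and all $r\in R_c^\pm$. The result is $\prod_rf_r(y_{c(r)})$ times a vector $v_b$ depending only on $b$, where $c(r)$ is the element with $r\in R_{c(r)}^+$.

This vector vanishes unless $b(R_c^+)=R_c^-$ for all $c$. Indeed, $r$ and $b(r)$ must have the same position. In case (R) the two colors at position $1$ cannot be matched with each other, because $\nu_{11}(\{1\})=\nu_{22}(\{1\})=0$ by \eqref{eq:nu}.

The group $\prod_c\fS(R_c^+)\times\fS(R_c^-)$ permutes the $v_b$. So the eigenspace is a quotient of the tensor product of the two-sided regular representations $\C[\fS_{|R_c^+|}]\cong\bigoplus_\lambda[\lambda]\otimes[\lambda]$. This representation is multiplicity free, and only pairs with $\lambda_c=\mu_c$ occur in it.
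\end{proof}

\subsection{Examples}

\begin{ex}
In case (R), let $\gamma=0$ and let $k$ be supported on the color $1_{12}$, with value $n$. Then $\varphi_\omega=(\det g_{22})^n$, and $\pi_\omega$ is the familiar representation in holomorphic sections of the $n$-th power of the dual determinant bundle over the restricted Gra\ss{}mannian. The diagrams supported on this color correspond to the unitary dual of $\U(n)$. For such parameters, Theorem~\ref{thm:mf} is an infinite dimensional version of the multiplicity freeness of tensor products of scalar type in \cite{Ko05}. It applies equally to the continuous families of spherical representations with bosonic, fermionic and Gaussian factors.
\end{ex}

\begin{ex}
In case (B), the functions $\delta\varphi_\omega$ are Voiculescu's characters of $\U(\infty)$. His parameters $\alpha^+$ and $\alpha^-$ correspond to the colors $y<0$ and $y>1$, and the parameters $\beta^\pm$ to the colors in $(0,1)$. Suppose that all these colors are simple, that is, $k\le1$. Then the irreducible admissible representations with the given asymptotic function are indexed by four partitions and a finitely supported $\mathbb Z$-valued function on the support of $k$.
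\end{ex}

\begin{rem}
Endow the restricted unitary group of $\ell^2(I_1)\oplus\ell^2(I_2)$ with the strong topology on the diagonal blocks and the Hilbert--Schmidt topology on the off-diagonal ones. The group $G$ of case (R) is dense in its identity component, and it lifts to the central extension defined by the determinant bundle. The subgroups $K(I\setminus S)$ shrink to the identity as $S$ grows. So an irreducible continuous unitary representation of the identity component, or of this extension, restricts to an irreducible admissible representation of $G$. It therefore appears in Theorem~\ref{thm:class}.
\end{rem}

\begin{thebibliography}{OO06}

\bibitem[BM92]{BM92} S. Berman and R. V. Moody, \emph{Lie algebras graded by finite root systems and the intersection matrix algebras of Slodowy}, Invent. Math. \textbf{108} (1992), 323--347.

\bibitem[Bo83]{Bo83} R. P. Boyer, \emph{Infinite traces of AF-algebras and characters of $\U(\infty)$}, J. Operator Theory \textbf{9} (1983), 205--236.

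\bibitem[Ho89]{Ho89} R. Howe, \emph{Remarks on classical invariant theory}, Trans. Amer. Math. Soc. \textbf{313} (1989), 539--570.

\bibitem[KV78]{KV78} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. \textbf{44} (1978), 1--47.

\bibitem[Ki73]{Ki73} A. A. Kirillov, \emph{Representations of the infinite-dimensional unitary group}, Dokl. Akad. Nauk SSSR \textbf{212} (1973), 288--290.

\bibitem[Ko05]{Ko05} T. Kobayashi, \emph{Multiplicity-free representations and visible actions on complex manifolds}, Publ. Res. Inst. Math. Sci. \textbf{41} (2005), 497--549.

\bibitem[Ko13]{Ko13} T. Kobayashi, \emph{Propagation of multiplicity-freeness property for holomorphic vector bundles}, in: Lie Groups: Structure, Actions, and Representations, Progr. Math. \textbf{306}, Birkh\"auser, 2013, 113--140.

\bibitem[MN]{MN} M. Miglioli and K.-H. Neeb, \emph{Multiplicity freeness of unitary representations in sections of holomorphic Hilbert bundles}, arXiv preprint, January 2018.

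\bibitem[Ne12]{Ne12} K.-H. Neeb, \emph{Semibounded representations of hermitian Lie groups}, Travaux Math. \textbf{21} (2012), 29--109.

\bibitem[Ne13]{Ne13} K.-H. Neeb, \emph{Holomorphic realization of unitary representations of Banach--Lie groups}, in: Lie Groups: Structure, Actions, and Representations, Progr. Math. \textbf{306}, Birkh\"auser, 2013, 185--223.

\bibitem[Ne14]{Ne14} K.-H. Neeb, \emph{Unitary representations of unitary groups}, arXiv:1308.1500.

\bibitem[Nes]{Nes} N. I. Nessonov, \emph{A complete classification of the admissible representations of infinite-dimensional classical matrix groups I, II}, Mat. Fiz. Anal. Geom. \textbf{8} (2001) and \textbf{9} (2002).

\bibitem[Ok97]{Ok97} A. Okounkov, \emph{On representations of the infinite symmetric group}, Zap. Nauchn. Sem. POMI \textbf{240} (1997), 166--228.

\bibitem[OO98]{OO98} A. Okounkov and G. Olshanski, \emph{Asymptotics of Jack polynomials as the number of variables goes to infinity}, Internat. Math. Res. Notices (1998), no.~13, 641--682.

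\bibitem[OO06]{OO06} A. Okounkov and G. Olshanski, \emph{Limits of $BC$-type orthogonal polynomials as the number of variables goes to infinity}, Contemp. Math. \textbf{417} (2006), 281--318.

\bibitem[Ol78]{Ol78} G. I. Olshanski, \emph{Unitary representations of the infinite-dimensional classical groups $\U(p,\infty)$, $\mathrm{SO}_0(p,\infty)$, $\mathrm{Sp}(p,\infty)$, and of the corresponding motion groups}, Funct. Anal. Appl. \textbf{12} (1978), 185--195.

\bibitem[Ol88]{Ol88} G. I. Olshanski, \emph{Method of holomorphic extensions in the theory of unitary representations of infinite-dimensional classical groups}, Funct. Anal. Appl. \textbf{22} (1988), 273--285.

\bibitem[Ol90]{Ol90} G. I. Olshanski, \emph{Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R.~Howe}, in: Representation of Lie Groups and Related Topics, Gordon and Breach, 1990, 269--463.

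\bibitem[Pi90]{Pi90} D. Pickrell, \emph{Separable representations for automorphism groups of infinite symmetric spaces}, J. Funct. Anal. \textbf{90} (1990), 1--26.

\bibitem[VK82]{VK82} A. M. Vershik and S. V. Kerov, \emph{Characters and factor representations of the infinite unitary group}, Soviet Math. Dokl. \textbf{26} (1982), 570--574.

\bibitem[Vo76]{Vo76} D. Voiculescu, \emph{Repr\'esentations factorielles de type $\mathrm{II}_1$ de $\U(\infty)$}, J. Math. Pures Appl. \textbf{55} (1976), 1--20.

\end{thebibliography}

\end{document}
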